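\documentclass[11pt]{amsart}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\size}{size}

\begin{document}

\title{The Sziklai bound for arbitrary point sets over a prime field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\bf Keywords}: Sziklai bound; Lunelli--Sce conjecture; arcs; multiple blocking sets; rational points}
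\thanks{{\bf Mathematics Subject Classification (2020)}: 51E21, 14G15, 94B65}

\begin{abstract}
Let $\varepsilon>0$ and let $p$ be a prime that is large in terms of $\varepsilon$. We prove that a subset of $\PP^2(\F_p)$ with at most $n$ points on each line has at most $(n-1)p+1$ points, for every $1\le n\le(1-\varepsilon)p$. In this range, therefore, the Sziklai bound for plane curves of degree $n$ holds with no curve in sight. This proves the Lunelli--Sce conjecture of 1964 in planes of prime order for all but $o(p)$ values of $n$. It was known for $n\le(p+3)/2$ by a theorem of Ball, and it can fail for $n=p-1$. Equivalently, a $t$-fold blocking set with $\varepsilon p\le t\le p$ has at least $(t+1)p$ points. The main step is to show that the R\'edei polynomial of a counterexample comes from a solution of a linear differential equation of bounded order.
\end{abstract}

\maketitle

\section{Introduction}

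Let $\CC$ be a plane curve of degree $n\ge2$ over a finite field $\F_q$, and assume that no line defined over $\F_q$ is a component of $\CC$. A basic problem is to bound the number $\mathrm{N}_q(\CC)$ of its rational points in terms of $n$ and $q$. Sziklai \cite{Sz} proposed the bound
\begin{equation}\label{eq:Sz}
\mathrm{N}_q(\CC)\le(n-1)q+1,
\end{equation}
and Homma and Kim proved it, up to a single exceptional quartic over $\F_4$; see \cite{HK}. The nonsingular curves attaining \eqref{eq:Sz} have been classified, the last case, $n=q-1$, being due to Ferreira and Speziali \cite{FS}.

By B\'ezout's theorem, the rational points of $\CC$ form a set with at most $n$ points on a line. A set of $k$ points of $\PP^2(\F_q)$ with this property is called a $(k,n)$-arc, and much of \cite{FS} is an analysis of such sets. They are far more plentiful than curves. For instance, it is observed in \cite{FS} that just one of the $194$ inequivalent $(36,6)$-arcs of $\PP^2(\F_7)$ is the set of points of an irreducible sextic. One is led to ask how much of \eqref{eq:Sz} depends on the curve.

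\begin{question}\label{q1}
For which $n$ and $q$ does every $(k,n)$-arc of $\PP^2(\F_q)$ satisfy $k\le(n-1)q+1$?
\end{question}

This question is much older than \eqref{eq:Sz}. Counting along the lines through a point gives Barlotti's bound $k\le(n-1)q+n$, and in 1964 Lunelli and Sce \cite{LS} conjectured that $k\le(n-1)q+1$ unless $n$ divides $q$. Hill and Mason \cite{HM} found counterexamples over fields of non-prime order. Blokhuis \cite{Bl2} proved the bound when $\gcd(n,q)=1$ and some line misses the arc. For $q=p$ prime, Ball \cite{Ba} proved it for all arcs with $n\le(p+3)/2$. For larger $n$ he obtained
\[
k\le(n-1)p+n-\frac{p+1}{2},
\]
which Daskalov \cite{Da} improved by one for some small primes; see \cite{BH} for a survey. Some restriction on $n$ is needed even over prime fields, since there are arcs with $n=p-1$ and $k=(n-1)p+2$ for $p=13$ \cite{BKW} and for $p=19,31,37,43$ \cite{CH}.

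Here we answer Question \ref{q1} over prime fields for all but $o(p)$ degrees. We show that, \emph{for every $\varepsilon>0$ and every sufficiently large prime $p$, each $(k,n)$-arc of $\PP^2(\F_p)$ with $1\le n\le(1-\varepsilon)p$ satisfies $k\le(n-1)p+1$}; see Theorem \ref{Main}.

The plan of the paper is the following.

Section 2 collects what we need on plane curves, arcs and the code of lines of the plane.

In Section 3 we study a hypothetical counterexample. As in \cite{Bl1,Ba}, we start from the R\'edei polynomial of its complement. We lift this polynomial to a form $F$ on the variety of point--line flags. Polynomials in a point and a direction that vanish along the lifts of given lines are also the basis of Lewko's incidence theorem \cite{Le}. The new step is that $F$ satisfies a linear differential equation of bounded order. From its singularities we deduce that the lines which contain unusually few points of the arc are essentially confined to a curve of bounded degree in the dual plane.

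Section 4 contains the proof of Theorem \ref{Main}. The Chebotarev density theorem and Voloch's theorem on large arcs reduce that curve to a conic, and the conic case is excluded by an exact computation.

Lastly, in Section 5 we give a consequence for linear codes and say what is left open.

\section{Background}

Throughout, $p$ is a large prime, $K=\overline{\F}_p$, $\Pi=\PP^2(\F_p)$ and $v=|\Pi|=p^2+p+1$. Points and lines defined over $\F_p$ are called rational. Sums over $Q$ and over $L$ run over the rational points and the rational lines.

\subsection{Arcs and blocking sets}
A $t$-fold blocking set is a subset of $\Pi$ with at least $t$ points on every rational line. The complement of a $(k,n)$-arc is a $(p+1-n)$-fold blocking set, and conversely.

\begin{theorem}[Ball \cite{Ba}]\label{Ball}
Let $B$ be a $t$-fold blocking set, with $p>3$ and $1\le t\le p$. If $t<p/2$, then $|B|\ge(t+\frac12)(p+1)$. If $t>p/2$, then $|B|\ge(t+1)p$.
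\end{theorem}

\begin{theorem}[Voloch \cite{Vo}]\label{Voloch}
For $p$ odd, a $(k,2)$-arc of $\Pi$ with $k>\frac{44}{45}p+\frac89$ is contained in an irreducible conic.
\end{theorem}

For a real function $g$ on $\Pi$, put $\hat g(L)=\sum_{Q\in L}g(Q)$ and $\Var g=\sum g^2-(\sum g)^2/v$. We define $\Var$ in the same way for functions on the rational lines. Double counting gives $\sum\hat g=(p+1)\sum g$ and $\sum\hat g^2=(\sum g)^2+p\sum g^2$, whence
\begin{equation}\label{eq:var}
\Var\hat g=p\Var g .
\end{equation}
The same holds with points and lines interchanged.

\subsection{Plane curves}
For a plane curve $\Gamma$ of degree $d$ over $K$, or for a nonzero form, let $m_\Gamma(Q)$ be its multiplicity at $Q$, and put
\[
M(\Gamma)=\sum_Q m_\Gamma(Q),\qquad \Delta(\Gamma)=d(p+1)-M(\Gamma).
\]
Both are additive over components. A rational line has $\Delta=0$. Any other irreducible curve has $\hat m_\Gamma\le d$ by B\'ezout's theorem, so $(p+1)M\le dv$ and $\Delta>0$. Recall also that $\sum_Q m_\Gamma(Q)(m_\Gamma(Q)-1)\le d^2$ when $\Gamma$ is irreducible.

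\begin{lem}\label{SV}
Let $\Gamma$ be irreducible over $K$, of degree $d\le p/4$, and not a rational line. Then $\Gamma$ has at most $d(d+p)/2$ rational points, and $M(\Gamma)\le3dp/4$.
\end{lem}
\begin{proof}
If $\Gamma$ is defined over $\F_p$, then $1<d<p$ and the St\"ohr--Voloch theorem gives at most $d(d+p-1)/2$ rational points; see \cite[Theorem 0.1]{SV} and \cite{CV}. Otherwise they all lie on a conjugate curve too, so there are at most $d^2$. Finally, $M(\Gamma)$ exceeds their number by at most $d^2/2$.
\end{proof}

The next lemma is a standard use of sectional monodromy; compare \cite{En}.

\begin{lem}\label{Cheb}
Let $\CC$ be a union of distinct absolutely irreducible curves over $\F_p$, each of degree at least $2$, of total degree at most $N$, and let $p$ be large in terms of $N$. There are a number $\rho\ge1/N!$ and a set of $O_N(1)$ lines over $K$ with the following property. Every $Q\in\Pi$ outside $\CC$ and these lines is on $\rho p+O_N(\sqrt p)$ rational lines that contain no rational point of $\CC$.
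\end{lem}
\begin{proof}
Let $d_i$ be the degrees of the components. As $p$ is large, they are reflexive. Intersecting lines with $\CC$ gives a cover of the dual plane. It is \'etale outside a reduced curve $\mathcal{B}$ of bounded degree, formed by the duals of the components and the pencils at the singular points of $\CC$. The geometric monodromy group $G$ is $2$-transitive on the sheets of each component, and a general tangent to a component yields a transposition. Hence $G=\prod S_{d_i}$, a group of order prime to $p$.

Suppose that the pencil of $Q$, a line of the dual plane, meets $\mathcal{B}$ transversally at smooth points. Its preimage in the normalized Galois closure is smooth by Abhyankar's lemma, and connected because it is an ample divisor. So the geometric monodromy group over the pencil is $G$. So is the arithmetic one, as the components are defined over $\F_p$. The Chebotarev density theorem for function fields gives the stated count, where $\rho$ is the proportion of elements of $G$ with no fixed sheet.

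If the pencil is not transversal, then either $Q\in\CC$, by biduality, or $Q$ lies on one of the lines given by the singular points of $\mathcal{B}$.
\end{proof}

\subsection{The code of lines}
A codeword is an $\F_p$-linear combination of the characteristic functions $\one_L$ of the rational lines. Constant functions are codewords, since $\sum_L\one_L=p+1$. Sz\H{o}nyi and Weiner \cite{SW} showed that codewords of weight up to about $p^{3/2}$ are supported on few lines. We need weights of order $p^2$, which can be reached by a Cayley--Bacharach argument combined with the St\"ohr--Voloch bound. These two tools are also used in \cite{DLZ}.

\begin{lem}\label{code}
Let $g:\Pi\to\mathbb{Z}$ reduce modulo $p$ to a codeword. Assume that $g$ is nonzero at no more than $10^{-4}p^2$ points, that $|g|\le2p/3$, and that $\sum_{Q\in L}|g(Q)|\le4p$ for all $L$. Then $g$ is an integer combination of the functions $\one_L$.
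\end{lem}
\begin{proof}
Let $h\ne0$ be any codeword whose support $Z$ has at most $10^{-4}p^2$ points, and let $G$ be a nonzero form of least degree $\alpha$ vanishing on $Z$. Then $G$ is squarefree and $\alpha(\alpha+1)/2\le|Z|$, so $\alpha<p/70$. We claim that each component $\Gamma$ of $G$ is a rational line with more than $p-\alpha$ points of $Z$.

A form of degree $p-1$ has sum zero over the rational points of a rational line, so $\sum_Qh(Q)H(Q)=0$ for all forms $H$ of degree $p-1$. Let $d=\deg\Gamma$ and $G_1=G/\Gamma$. By minimality $hG_1$ is not identically zero on $\Pi$. Hence $Z\cap\Gamma$ fails to impose independent conditions on forms of degree $s=p-1-\alpha+d$. That is, its ideal sheaf $\mathcal{I}$ on $\Gamma$ has $H^1(\mathcal{I}(s))\ne0$. By duality on the integral curve $\Gamma$, this gives $ds-|Z\cap\Gamma|\le d(d-3)$. Thus $|Z\cap\Gamma|\ge d(p+2-\alpha)$, and Lemma \ref{SV} proves the claim.

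Now we may assume $g\neq0$, and we take $h=g\bmod p$. Let $L$ be a component of $G$, and let $G_1=G/L$. On $L$, the function $hG_1$ is orthogonal to the binary forms of degree $p-\alpha$. So are the forms of degree $\alpha-1$, and by comparing dimensions $hG_1$ agrees with one of them, say $U$. At least $p/2$ points of $L$ have $|g|\le8$, so $g$ takes some value $a_L\in[-8,8]$ at least $p/34>\alpha$ times on $L$. Therefore $U=a_LG_1$ on $L$.

It follows that the codeword $h-\sum a_L\one_L$, summed over the components of $G$, is supported on the singular points of $G$. There are at most $|Z|$ of these, and at most $\alpha$ on any line. By the claim, this codeword is zero. So $g-\sum a_L\one_L$ is divisible by $p$ and has absolute value at most $2p/3+8\alpha<p$. Hence it vanishes.
\end{proof}

\section{Preliminary results}

Fix $0<\varepsilon<1/2$. From now on, constants implied by $O(\cdot)$ depend only on $\varepsilon$ unless indicated, and $p$ is large in terms of all fixed parameters. We dualize a hypothetical counterexample. So let $B$ be a set of rational \emph{lines} such that every point of $\Pi$ is on at least $t$ of them, where
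\[
\varepsilon p\le t\le p,\qquad |B|=t(p+1)+c<(t+1)p .
\]
By Theorem \ref{Ball},
\begin{equation}\label{eq:ct}
t<p/2,\qquad c\ge(p+1)/2,\qquad c+t\le p-1 .
\end{equation}
Let $R$ be the product of the equations of the lines of $B$; this is the R\'edei polynomial. Put $\tau=t/p$ and
\[
f(Q)=m_R(Q)-t\ge0 .
\]
Double counting and the dual of \eqref{eq:var} give
\begin{equation}\label{eq:f}
\begin{gathered}
\hat f=c+p\one_B,\qquad \sum f=tp+c(p+1)\le p^2,\\
\sum f^2=\tau(1-\tau)p^3+O(p^2)\le p^3 .
\end{gathered}
\end{equation}
The aim of this section is Proposition \ref{curve}, which says that nearly all of $\sum f^2$ comes from the points of a curve of bounded degree.

\subsection{Lifting the R\'edei polynomial}
Let $X=(x,y,z)$ and $\xi=(\xi_1,\xi_2,\xi_3)$ be point and line coordinates. The flag variety $\mathcal{F}\subset\PP^2\times\PP^2$ is given by $X\cdot\xi=0$. Its coordinate ring
\[
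S=K[X,\xi]/(X\cdot\xi)
\]
is a unique factorization domain, as $X\cdot\xi$ is a quadratic form of rank $6$. It is bigraded by the degrees in $X$ and in $\xi$, and for $a,b\ge0$ we have
\begin{equation}\label{eq:dim}
S_{a,b}=H^0(\mathcal{F},\OO(a,b)),\qquad \dim S_{a,b}=\tfrac12(a+1)(b+1)(a+b+2).
\end{equation}
The \emph{lift} of a line $L$ is the curve $\{(X,L):X\in L\}$ in $\mathcal{F}$.

Write $X^p=(x^p,y^p,z^p)$ and $\Phi=X^p\cdot\xi\in S_{p,1}$. For $H\in S_{a,b}$ let
\[
H^*(X)=H(X;X\times X^p),
\]
a form of degree $a+b(p+1)$. In the chart $z=1$ we have $\Phi=(x^p-x)\xi_1+(y^p-y)\xi_2$. Hence the surface $\Sigma=\{\Phi=0\}\subset\mathcal{F}$ is the blow-up of $\PP^2$ at $\Pi$. If $E$ is the exceptional divisor, then $\OO_\Sigma(0,1)$ is the pullback of $\OO(p+1)$ twisted by $-E$. So the sections of $\OO_\Sigma(a,b)$ are the forms of degree $a+b(p+1)$ with multiplicity at least $b$ at every point of $\Pi$, and $H\mapsto H^*$ is restriction to $\Sigma$. In particular $\Phi$ is prime, and $H^*=0$ if and only if $\Phi\mid H$.

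Let $Q\in\Pi$, and take coordinates over $\F_p$ with $Q=(0:0:1)$. Let $\mathfrak{p}_Q=(x,y,\xi_3)$ be the ideal of the flags with point $Q$, and let $A_Q$ be the localization of $S$ at $\mathfrak{p}_Q$. It is a regular local ring of dimension $2$, and $A_Q/(\xi_3)$ is a discrete valuation ring with uniformizer $x$. We write $\ord_QH$ for the valuation of the image of $H$ in this ring. For $H\in S_{a,b}$ it is the order at $x=0$ of $H(x,\lambda x,1;\lambda,-1,0)$, with $\lambda$ an indeterminate. In other words, it is the order of $H$ along the generic line through $Q$. For $z=1$,
\begin{equation}\label{eq:cross}
X\times X^p=(y-y^p,\;x^p-x,\;xy^p-yx^p),
\end{equation}
so $H^*$ agrees with $H(x,y,1;y,-x,0)$ up to terms of degree at least $b+p-1$. Therefore
\begin{equation}\label{eq:ord}
\min\{m_{H^*}(Q)-b,\;p-1\}=\min\{\ord_QH,\;p-1\}.
\end{equation}

The next proposition is where the failure of the Sziklai bound enters.

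\begin{prop}\label{lift}
There is $F\in S_{c,t}$ with $F^*=R$. It vanishes on the lift of every line of $B$, and $\ord_QF=f(Q)\le c$ for all $Q\in\Pi$.
\end{prop}
\begin{proof}
The form $R$ is a section of $\OO_\Sigma(c,t)$, so it suffices to show that $H^1(\mathcal{F},\OO(c-p,t-1))=0$. Line bundles on $\PP^2\times\PP^2$ have no $H^1$. Hence this group is the kernel of multiplication by $X\cdot\xi$ on
\[
H^2\big(\PP^2\times\PP^2,\OO(c-p-1,t-2)\big).
\]
Put $s=p-c-2$. Then $t-1\le s<p$ by \eqref{eq:ct}. By Serre duality, and since $s<p$, the last group is the space of forms of bidegree $(s,t-2)$ in variables $(u,\xi)$, on which the coordinates of $X$ act as the derivatives $\partial/\partial u_i$. So we must show that $E_+=\sum\xi_i\,\partial/\partial u_i$ is injective on it.

Let $E_-=\sum u_i\,\partial/\partial\xi_i$. The commutator $[E_+,E_-]$ multiplies a form by its degree in $\xi$ minus its degree in $u$. If $E_+\varphi=0$, induction gives
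\[
E_+E_-^i\varphi=i(t-1-s-i)E_-^{i-1}\varphi .
\]
For $1\le i\le t-1$ we have $-s\le t-1-s-i\le-1$, so the scalar is nonzero modulo $p$. As $E_-^{t-1}\varphi=0$, descending induction gives $\varphi=0$. Thus $F$ exists.

If $X$ is a non-rational point of a rational line $L$, then $X\times X^p$ represents $L$. So $F$ vanishes on the lift of $L$ when $L\in B$. Since $f(Q)\le p+1-t<p-1$, \eqref{eq:ord} gives $\ord_QF=f(Q)$. This is at most $c$, the degree of $F$ in $X$.
\end{proof}

We record the lacunary polynomials of Blokhuis and Ball \cite{Bl1,Ba}, which can be read off from $F$.

\begin{lem}\label{lac}
Let $L\in B$, and let $x$ be a coordinate identifying $L$ with $\PP^1$ over $\F_p$. Then
\[
\prod_{a\in\F_p}(x-a)^{f(a)}=x^pg+h,\qquad \deg g=c-f(\infty),\quad\deg h\le c,
\]
and $\sum_{a\in\F_p}\max\{f(a)-1,0\}\le\deg g+c$.
\end{lem}
\begin{proof}
Take $L=\{y=0\}$ and $z=1$, and represent $F$ by a bihomogeneous polynomial. By \eqref{eq:cross},
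\[
R_y(x,0,1)=(x^p-x)^{t-1}\big((x^p-x)F_y+F_{\xi_1}-x^pF_{\xi_3}\big),
\]
with the partial derivatives evaluated at $(x,0,1;0,1,0)$. The left side is a nonzero constant times $\prod(x-a)^{t-1+f(a)}$. This gives $g$ and $h$ of degree at most $c$. The product has degree $p+c-f(\infty)\ge p$, which determines $\deg g$.

Put $\Psi=x^pg+h$. Then $w=g\Psi'-g'\Psi=gh'-g'h$ vanishes to order at least $f(a)-1$ at $a$, so it remains to see that $w\ne0$. If $w=0$, then $h$ is a constant multiple of $g$, because the degrees are less than $p$. Then $\Psi$ has a root of multiplicity at least $p$, contrary to $f\le c$.
\end{proof}

\subsection{A differential equation}
Fix $\omega\in K^3$ with coordinates linearly independent over $\F_p$, and let
\[
D=(\xi\times\omega)\cdot\Big(\frac{\partial}{\partial x},\frac{\partial}{\partial y},\frac{\partial}{\partial z}\Big).
\]
This is a derivation of $S$ of bidegree $(-1,1)$. It is tangent to the lifts of all lines, and it kills the $\xi_i$ and $\Phi$. In coordinates adapted to $Q$ as above, $Dx=\xi_2\omega_3-\xi_3\omega_2$ is a unit of $A_Q$. So $D$ lowers $\ord_Q$ by exactly one as long as $0<\ord_Q<p$. In particular,
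\begin{equation}\label{eq:unit}
\ord_QD^iF\ge f(Q)-i\ \text{ for all $i$},\qquad D^{f(Q)}F\text{ is a unit of }A_Q .
\end{equation}

Let $1\le j\le p/4$. The space $S_{c+t,t+2j}$ has dimension of order $p^3$, but few of its elements vanish on our lines.

\begin{lem}\label{few}
Let $J\subset S_{c+t,t+2j}$ be the space of elements vanishing on the lifts of all lines of $B$. Then $\dim J\le16jp^2$.
\end{lem}
\begin{proof}
For $H\in J$ we have $H^*=RT$, where $T$ is a form of degree $t+2j(p+1)$ with $m_T(Q)\ge2j-f(Q)$ for all $Q$. The map $H\mapsto T$ is injective, since $c+t<p$ prevents $\Phi$ from dividing a nonzero $H$. A nonzero $T$ cannot have multiplicity at least $2j+2$ at all points of $\Pi$, because $\Delta(T)\ge0$ would then force $\deg T>(2j+2)p$. So $T$ is determined by its Taylor coefficients of degrees from $2j-f(Q)$ to $2j+1$ at the points $Q$. Their number is at most $(2j+2)\sum_Q(f(Q)+2)\le16jp^2$.
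\end{proof}

Define the \emph{size} of a nonzero element of bidegree $(a,b)$ to be $a/p+b/j$.

\begin{prop}\label{ODE}
There is a constant $C=C(\varepsilon)$ such that, if $C<j\le p/4$, there are nonzero bihomogeneous $\sigma,W\in S$ with
\[
\size\sigma\le C/j,\qquad \size W\le C,\qquad W^*\ne0,
\]
and $\ord_QW\ge f(Q)-C$ for every $Q\in\Pi$ with $\sigma\notin\mathfrak{p}_Q$.
\end{prop}
\begin{proof}
The ring $S[D]$ of differential operators is bigraded, with $D$ of bidegree $(-1,1)$, and we define the size of a bihomogeneous operator by the same formula. Since $j\le p$, the size of its leading coefficient is at most the size of the operator.

\smallskip\noindent\emph{Step 1: many operators kill $F$.}
Consider the operators $\sum_{i=0}^ja_iD^i$ with $a_i\in S_{t+i,2j-i}$. They have bidegree $(t,2j)$, so size at most $3$, and they map $F$ into $J$. Call one of them a \emph{relation} if it kills $F$. Let $\Lambda_i\subset S_{t+i,2j-i}$ be the space of coefficients of $D^i$ in the relations of order at most $i$. The space of relations has dimension $\sum\dim\Lambda_i$, so Lemma \ref{few} gives
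\[
\sum_{i=0}^j\operatorname{codim}\Lambda_i\le16jp^2 .
\]
If $\Lambda_i=0$, its codimension is at least $t^2j/2$ by \eqref{eq:dim}. Otherwise let $s_i$ be the greatest common divisor of $\Lambda_i$, of bidegree $(\alpha,\beta)$ say. Then $\Lambda_i\subset s_iS_{t+i-\alpha,2j-i-\beta}$, and \eqref{eq:dim} gives
\[
\operatorname{codim}\Lambda_i\ge\tfrac12\max\{\alpha jt,\ \beta t^2\}\ge\tfrac14\varepsilon^2jp^2\size s_i .
\]
With $\kappa=\lceil64/\varepsilon^2\rceil$ we conclude that
\begin{equation}\label{eq:kappa}
\#\{i:\Lambda_i=0\}\le\kappa,\qquad\sum_{\Lambda_i\ne0}\size s_i\le\kappa .
\end{equation}
We assume $j>4\kappa$. Then there is a nonzero relation of order at most $\kappa$.

\smallskip\noindent\emph{Step 2: a minimal operator.}
Put $C_\kappa=3$ and $C_{r-1}=(\kappa+1)C_r+\kappa+3$ for $r=\kappa,\dots,1$. Let $r\le\kappa$ be least such that some nonzero bihomogeneous $\cP\in S[D]$ of order at most $r$ and size at most $C_r$ kills $F$. Then $r\ge1$, and $\cP$ has order exactly $r$.

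Let $\mathbb{K}$ be the fraction field of $S$ and $\mathcal{M}=\mathbb{K}[D]/\mathbb{K}[D]\cP$. This is a $\mathbb{K}$-vector space with basis $1,D,\dots,D^{r-1}$, on which $D$ acts by left multiplication. For a prime element $\pi$ of $S$, let $S_\pi$ be the localization at $(\pi)$ and put
\[
\LL_{i,\pi}=S_\pi+S_\pi D+\dots+S_\pi D^i\subset\mathcal{M}.
\]
For $i\ge r$, the cyclic module $\LL_{i,\pi}/\LL_{i-1,\pi}$ is killed by the leading coefficient of any operator of order $i$ in $S[D]\cap\mathbb{K}[D]\cP$. Let $\ell_i(\pi)$ be its length, and define
\[
\sigma_i=\prod_\pi\pi^{\ell_i(\pi)},\qquad W_i=\sigma_r\sigma_{r+1}\cdots\sigma_i,\qquad W_{r-1}=1 .
\]
The operator $D^{i-r}\cP$ shows that $\sigma_i$ divides the leading coefficient of $\cP$. So $\sigma_i$ is bihomogeneous, of size at most $C_r$.

We claim that every relation lies in $\mathbb{K}[D]\cP$. If not, let $\cQ$ be a counterexample of least order $i$. Then $i\ge r$, by the choice of $r$. For $r\le k<i$ with $\Lambda_k\ne0$ we have $\sigma_k\mid s_k$, by the choice of $i$. So \eqref{eq:kappa} gives $\size W_i\le\kappa+(\kappa+1)C_r$. Since $W_i\LL_{i,\pi}\subset\LL_{r-1,\pi}$ for all $\pi$, the remainder of $W_i\cQ$ modulo $\cP$ has coefficients in $S$. It is a nonzero bihomogeneous operator that kills $F$, of order less than $r$ and size at most $C_{r-1}$. This contradicts the choice of $r$, and proves the claim.

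Hence $\sigma_k\mid s_k$ whenever $r\le k\le j$ and $\Lambda_k\ne0$. There are at least $j/2$ such indices, so one of them, say $i$, has $\size s_i\le2\kappa/j$. Put
\[
\sigma=s_i,\qquad W=W_{i-1}.
\]
Then $\size W\le\kappa+\kappa C_0$. Moreover, if $\pi\nmid\sigma$, then $\LL_{i,\pi}=\LL_{i-1,\pi}$, and so
\begin{equation}\label{eq:stable}
D\LL_{i-1,\pi}\subset\LL_{i-1,\pi}.
\end{equation}

\smallskip\noindent\emph{Step 3: $W^*\ne0$.}
The degree of $\sigma$ in $X$ is less than $p$, so \eqref{eq:stable} holds for $\pi=\Phi$. As $D\Phi=0$, the operator $D$ acts on $\LL_{i-1,\Phi}/\Phi\LL_{i-1,\Phi}$. This is an $r$-dimensional space over the residue field, spanned by the powers of $D$. Once a power of $D$ lies in the span of the earlier ones, so do all later powers. Hence $1,\dots,D^{r-1}$ is a basis. By Nakayama's lemma $\LL_{i-1,\Phi}=\LL_{r-1,\Phi}$, that is, $\Phi\nmid W$.

\smallskip\noindent\emph{Step 4: $W$ behaves like a Wronskian.}
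Suppose $\sigma\notin\mathfrak{p}_Q$, and let
\[
\LL=\bigcap_{\pi\in\mathfrak{p}_Q}\LL_{i-1,\pi}.
\]
This is the double dual of $A_Q+A_QD+\dots+A_QD^{i-1}$. A finitely generated reflexive module over a regular local ring of dimension $2$ is free, so $\LL$ is free of rank $r$ over $A_Q$. By \eqref{eq:stable} it contains all powers of $D$.

The $\mathbb{K}$-linear map $\mathrm{ev}:\mathcal{M}\to\mathbb{K}$ given by $\cQ\mapsto\cQ F$ sends $\LL$ into $\bigcap_{\pi\in\mathfrak{p}_Q}S_\pi=A_Q$, and onto it by \eqref{eq:unit}. So $\LL$ has a basis for which the first coordinate is $\mathrm{ev}$. The determinant of $1,D,\dots,D^{r-1}$ in this basis lies in the ideal $(F,DF,\dots,D^{r-1}F)$ of $A_Q$. Its valuation at each $\pi\in\mathfrak{p}_Q$ is the length of $\LL_{i-1,\pi}/\LL_{r-1,\pi}$, so it equals $W$ up to a unit. By \eqref{eq:unit}, $\ord_QW\ge f(Q)-r+1$.
\end{proof}

\subsection{Concentration on a curve}
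By \eqref{eq:ord} and Proposition \ref{ODE}, the multiplicities of the plane curve $W^*$ dominate $f$ away from $\sigma$. The next lemma shows that its rational lines and its components of large degree account for little of $f$.

\begin{lem}\label{large}
Let $0<\theta<1/2$. Let $\Gamma$ be an irreducible curve of degree $d$ which is either a rational line or has $d>p/4$, and let $\Delta=\Delta(\Gamma)$. Then
\[
\sum_Qf(Q)m_\Gamma(Q)\le2\theta^{-2}pd+4\theta p\Delta .
\]
\end{lem}
\begin{proof}
For a rational line this follows from \eqref{eq:f}. Let $d>p/4$, and write $m=m_\Gamma$. Since $\hat m\le d$,
\[
\sum fm=\sum_{L\in B}\hat m(L)-tM(\Gamma)\le cd+t\Delta .
\]
This suffices if $\Delta\le\theta^{-2}d$, so assume $\Delta>\theta^{-2}d$. The mean of $m$ is at most $d/p$. By \eqref{eq:f} and the Cauchy--Schwarz inequality, $\sum fm\le pd+(p^3\Var m)^{1/2}$. It is therefore enough to prove
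\begin{equation}\label{eq:V}
\Var m\le10\theta^2\Delta^2/p .
\end{equation}
From $\sum m(m-1)\le d^2$, $\sum m=d(p+1)-\Delta$ and $v\le(p+1)^2$ we get
\begin{equation}\label{eq:V1}
\Var m\le d(p+1)+2d\Delta/p .
\end{equation}

For a second estimate, put $\delta(L)=d-\hat m(L)\ge0$, so that $\sum\delta=\Delta(p+1)-dp$. Consider the map $\psi:X\mapsto X\times X^p$ from the normalization of $\Gamma$ to the dual plane. By \eqref{eq:cross} its base divisor has degree $M(\Gamma)$. So it has some degree $e$ onto a curve $\Gamma'$ of degree $\Delta/e$. If $\xi=\psi(X)$ is not rational, then $X$ is the intersection of the lines $\xi$ and $\xi^{1/p}$. Thus $\psi$ is generically injective, and $e$ is a power of $p$. Also, $\Gamma'$ is not a rational line, because for $Q\in\Pi$ the form $Q\cdot(X\times X^p)$ is the product of the rational lines through $Q$.

For $L=\{y=0\}$, the first and third coordinates of $X\times X^p$ are divisible by $y$. After removal of the base divisor, they therefore vanish on a common effective divisor of degree $\delta(L)$. Hence $\delta(L)\le e\,m_{\Gamma'}(L)$, and the same holds for every rational line $L$.

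If $\deg\Gamma'\le p/4$, Lemma \ref{SV} gives $\sum\delta\le3\Delta p/4$, so $\Delta\le4d$, contrary to our assumption. Thus $\Delta>ep/4$. If $e\ge p$, then $\Delta>p^2/4$, and \eqref{eq:V} follows from \eqref{eq:V1} and $d<\theta^2\Delta$. If $e=1$, then $\sum\delta(\delta-1)\le\Delta^2$. The computation giving \eqref{eq:V1}, together with \eqref{eq:var}, now yields
\[
p\Var m=\Var\delta\le\Delta(p+1)+2d\Delta .
\]
Since $p/4<d<\theta^2\Delta$, we obtain \eqref{eq:V} again.
\end{proof}

\begin{prop}\label{curve}
For every $0<\theta<1/2$ there is a plane curve $\CC$ over $K$, of degree bounded in terms of $\varepsilon$ and $\theta$, such that
\[
\sum_{Q\notin\CC}f(Q)^2=O(\theta p^3).
\]
\end{prop}
\begin{proof}
Apply Proposition \ref{ODE} with $j=\lfloor\theta^3p\rfloor$. Both degrees of $\sigma$ are $O(\theta^{-3})$. The points $Q$ with $\sigma\in\mathfrak{p}_Q$ lie on the curve $\sigma(X;X\times Y)=0$, where $Y\in K^3$ is chosen so that this form is nonzero. We put this curve in $\CC$.

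Let $(a,b)$ be the bidegree of $W$, so $a=O(p)$ and $b=O(\theta^3p)$. Write $W^*=\prod\Gamma_i^{\nu_i}$, with distinct irreducible $\Gamma_i$ of degree $d_i$. As $W^*$ has multiplicity at least $b$ at every rational point,
\begin{equation}\label{eq:sums}
\sum\nu_id_i=a+b(p+1)=O(\theta^3p^2),\qquad\sum\nu_i\Delta(\Gamma_i)\le a(p+1)+bp=O(p^2).
\end{equation}
By Lemma \ref{large} and \eqref{eq:sums}, the rational lines and the components of degree greater than $p/4$ contribute $O(\theta p^3)$ to $\sum_Qf(Q)m_{W^*}(Q)$.

Each remaining component has $\Delta(\Gamma_i)\ge d_ip/4$ by Lemma \ref{SV}, so the sum of $\nu_id_i$ over these is $O(p)$. Those among them with $\nu_i\ge\theta^2p$ have total degree $O(\theta^{-2})$, and we put them in $\CC$. Let $g=\sum\nu_im_{\Gamma_i}$, summed over the others. By B\'ezout's theorem,
\[
\sum g^2\le\Big(\sum\nu_id_i\Big)^2+\sum\nu_i^2M(\Gamma_i)=O(\theta^2p^3),
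\]
so $\sum fg=O(\theta p^3)$. Altogether $\sum_{Q\notin\CC}f(Q)m_{W^*}(Q)=O(\theta p^3)$. Finally, for $Q\notin\CC$ we have $f(Q)\le m_{W^*}(Q)+C$, by \eqref{eq:ord} and Proposition \ref{ODE}. As $\sum f\le p^2$, the result follows.
\end{proof}

\section{The Sziklai bound for arcs}

We keep the assumptions of Section 3, and fix $\gamma>0$ sufficiently small in terms of $\varepsilon$. We first show that $B$ must resemble the set of secants of a conic.

\begin{prop}\label{conic}
We have $c=(\frac12+O(\gamma))p$. Moreover, there are an irreducible conic $\cX$ and a set $\cA\subset\cX(\F_p)$ with $|\cA|=(1-O(\gamma))p$ such that $f\ge c-\gamma p$ on $\cA$. Every line through two points of $\cA$ belongs to $B$.
\end{prop}
\begin{proof}
Let $\CC$ be given by Proposition \ref{curve} with $\theta=\gamma^2$, and let $N$ be the bound on its degree. Let $\CC_0$ be the union of its absolutely irreducible components that are defined over $\F_p$ and have degree at least $2$. The sum of $f$ over the rational points of any line is at most $2p$, and a component not defined over $\F_p$ has at most $N^2$ rational points. Since $f\le c<p$, we still have
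\begin{equation}\label{eq:C0}
\sum_{Q\notin\CC_0}f(Q)^2=O(\gamma^2p^3).
\end{equation}

Let $\mathcal{Z}$ be the set of rational lines with no rational point of $\CC_0$, and let $z(Q)$ be the number of them through $Q$. Then $z=0$ on $\CC_0$. By Lemma \ref{Cheb}, $z=\rho p+O_N(\sqrt p)$ elsewhere, apart from $O_N(1)$ lines. Hence $|\mathcal{Z}|=\rho p^2+O_N(p^{3/2})$, and \eqref{eq:f} gives
\[
c|\mathcal{Z}|\le\sum_{L\in\mathcal{Z}}\hat f(L)=\sum_Qf(Q)z(Q)\le\rho p\Big(tp+c(p+1)-\sum_{Q\in\CC_0}f(Q)\Big)+O_N(p^{5/2}).
\]
Therefore $\sum_{Q\in\CC_0}f(Q)\le tp+O_N(p^{3/2})$. Together with \eqref{eq:f} and \eqref{eq:C0}, this yields
\[
\sum_{Q\in\CC_0}f(Q)\big(p-t-f(Q)\big)=O(\gamma^2p^3),
\]
where all terms are nonnegative, because $f\le c<p-t$.

Let $\cA$ be the set of rational points of $\CC_0$ with $f\ge p-t-\gamma p$. The sum of $f$ over $\CC_0\setminus\cA$ is $O(\gamma p^2)$, so $\sum_{Q\notin\cA}f(Q)^2=O(\gamma p^3)$. Since $|\cA|\le3p$ by \eqref{eq:f}, we get
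\begin{equation}\label{eq:A}
\sum\big(f-(p-t)\one_\cA\big)^2=O(\gamma p^3),\qquad(1-\tau)|\cA|=(\tau+O(\gamma))p .
\end{equation}
In particular $|\cA|\ge\varepsilon p/2$, and $p-t-\gamma p\le c<p-t$.

Two points of $\cA$ have total weight at least $2(c-\gamma p)>c$, so by \eqref{eq:f} the line joining them is in $B$. If it contained a third point of $\cA$, then Lemma \ref{lac}, with a coordinate in which all three are finite, would give $3(c-\gamma p-1)\le2c$. This is false, as $c>p/2$. So no three points of $\cA$ are collinear.

By \eqref{eq:var}, \eqref{eq:f} and \eqref{eq:A}, the function $\one_B(L)-(1-\tau)|L\cap\cA|$ has $\Var$ equal to $O(\gamma p^2)$ and mean $O(\gamma)$. Hence
\[
\sum_L\big(\one_B(L)-(1-\tau)|L\cap\cA|\big)^2=O(\gamma p^2).
\]
There are $|\cA|(p+2-|\cA|)$ lines meeting $\cA$ in exactly one point, and each contributes at least $\varepsilon^2$ to this sum. So $|\cA|=(1-O(\gamma))p$. Now \eqref{eq:A} gives $\tau=\frac12+O(\gamma)$, hence the value of $c$, and Theorem \ref{Voloch} gives the conic.
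\end{proof}

We can now prove the main result.

\begin{theorem}\label{Main}
For every $\varepsilon>0$ there is $p_0$ such that the following hold for all primes $p\ge p_0$.
\begin{itemize}
\item[(i)] If $\varepsilon p\le t\le p$, every $t$-fold blocking set of $\PP^2(\F_p)$ has at least $(t+1)p$ points.
\item[(ii)] If $1\le n\le(1-\varepsilon)p$, every $(k,n)$-arc of $\PP^2(\F_p)$ satisfies $k\le(n-1)p+1$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (ii) follows from (i) by taking complements, with $t=p+1-n$. Suppose that (i) fails, where we may assume $\varepsilon<1/2$. After dualizing we are in the situation of Section 3. Let $\cA\subset\cX$ be as in Proposition \ref{conic}.

We first determine $f$ on a line $L$ through two points of $\cA$. Choose a coordinate $x$ on $L$ in which they are $0$ and $\infty$, and let $g,h$ be as in Lemma \ref{lac}. Then $\deg g\le\gamma p$, and $h=x^{f(0)}h_1$ with $\deg h_1\le\gamma p$. With $s=\frac{p+1}{2}-f(0)=O(\gamma p)$, we have
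\[
\Psi:=\prod_{a\in\F_p^*}(x-a)^{f(a)}=x^{(p-1)/2}\,x^sg+h_1 .
\]
Its degree is at least $p-c$, and Lemma \ref{lac} gives $\sum_{a\in\F_p^*}\max\{f(a)-1,0\}\le2\gamma p+1$. So $\Psi$ has at least $p/3$ distinct roots. Each is a root of the Laurent polynomial $x^{2s}g^2-h_1^2$, whose exponents are all $O(\gamma p)$. Therefore $x^sg=\pm h_1$, and
\[
\Psi=h_1\cdot\big(1\pm x^{(p-1)/2}\big).
\]
The equation of $\cX$ restricts to a constant multiple of $x$. So the squares and the nonsquares of $\F_p^*$ are, in some order, the points of $L$ that are internal and external to $\cX$. We conclude that, apart from at most $\gamma p+2$ \emph{exceptional} points including $0$ and $\infty$, the function $f$ agrees on $L$ with the characteristic function of one of these two classes.

Two such lines belonging to different classes meet at a point that is exceptional for one of them. So there are $O(\gamma p^4)$ such pairs, and one class occurs for only $O(\gamma p^2)$ lines. Let $Y\subset\Pi$ be the other class. All but $O(\gamma p^2)$ secants of $\cX$ join two points of $\cA$ and belong to $Y$, and every rational point off $\cX$ is on at least $(p-1)/2$ secants. Hence $f=\one_Y$ at all but $O(\gamma p^2)$ points.

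We compare $B$ with an exact model. If $Y$ is the set of internal points, let $B_0$ be the set of secants of $\cX$ and put $t_0=(p-1)/2$. If $Y$ is the set of external points, let $B_0$ be the set of secants and tangents and put $t_0=(p+1)/2$. In both cases
\[
f_0:=\sum_{L\in B_0}\one_L-t_0=\one_Y+\frac{p+1}{2}\one_{\cX(\F_p)} .
\]
The function $f-f_0$ reduces to a codeword, and it is nonzero at $O(\gamma p^2)$ points. Its absolute value is at most $c\le2p/3$, and has sum at most $4p$ on every line. By Lemma \ref{code}, $f-f_0$ is an integer combination of the $\one_L$. Hence so is the constant function $t_0-t$. Summing over $\Pi$, we see that $p+1$ divides $(t_0-t)v$, and therefore $t=t_0$. But then $c+t\ge\frac{p+1}{2}+\frac{p-1}{2}=p$, which contradicts \eqref{eq:ct}.
\end{proof}

\section{Final remarks}

\subsection{On codes meeting the Griesmer bound}
The length of a linear code over $\F_p$ of dimension $3$ and minimum distance $d$ is at least $d+\lceil d/p\rceil+\lceil d/p^2\rceil$, by the Griesmer bound. Theorem \ref{Main} excludes equality for a new range of distances.

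\begin{corollary}
Let $\varepsilon>0$ and let $p$ be a sufficiently large prime. If $d=sp-c$ with $0\le c<s\le(1-\varepsilon)p$, then no linear code over $\F_p$ of dimension $3$ and minimum distance $d$ meets the Griesmer bound.
\end{corollary}
\begin{proof}
The columns of a generator matrix of such a code form a multiset of $k=d+s+1$ points with at most $n=s+1$ on a line. A repeated point would give $k\le2+(p+1)(n-2)=(s-1)p+s+1$, which is false. So we have a $(k,n)$-arc with $k\ge(n-1)p+2$, contrary to Theorem \ref{Main} applied with $\varepsilon/2$.
\end{proof}

\subsection{On optimal arcs and the remaining degrees}
The bound of Theorem \ref{Main} is attained by conics and by two classical examples of Barlotti; see \cite{BH}. These are the internal points of a conic together with one of its points, for $n=(p+1)/2$, or with all of its points, for $n=(p+3)/2$. They are the reason why the last step of our proof has to be exact.

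We have not classified the arcs attaining the bound, which would be the analogue for point sets of the classification in \cite{FS}. When $k=(n-1)p+1$, the cohomology group in Proposition \ref{lift} no longer vanishes. Nor does our method reach degrees very close to $p$, as its constants grow at least exponentially in $1/\varepsilon$, and we have not computed $p_0$. In view of \cite{BKW,CH}, what remains of Question \ref{q1} for large primes is to decide how small $p-n$ must be for the bound to fail. Theorem \ref{Main} shows that it must be $o(p)$.

\end{document}
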